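\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}

\title[The generic threshold for anomalous dissipation]{Half a derivative is the generic threshold for anomalous dissipation in passive scalar transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

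\begin{abstract}
Let $u\in L^2([0,1];H^s(\T^d))$ be any divergence-free field with $s>1/2$. We prove that for almost every constant vector $V$, the transport equation with velocity $u+V$ has unique bounded solutions and there is no anomalous dissipation. The exponent is sharp: for $\alpha<1/2$, a single random perturbation makes every field in $L^\infty([0,1];C^\alpha(\T^d))$ dissipate anomalously with probability one. Anomalous dissipation is therefore prevalent below H\"older exponent $1/2$ and shy above it. The proof also yields a unique flow for Newton's equation with a bounded, time-dependent force in $L^2H^s$, $s>1/2$, improving the exponent $3/4$ of Champagnat and Jabin.
\end{abstract}

\maketitle

\section{Introduction}

Consider the advection--diffusion equation
\begin{equation}\label{eq:ADE}
\partial_tf^\nu+U\cdot\nabla f^\nu=\nu\Delta f^\nu,\qquad f^\nu|_{t=0}=f_0\in L^\infty(\T^d),
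\end{equation}
on $\T^d=\R^d/2\pi\Z^d$, $d\ge2$. Tori carry normalized Lebesgue measure, and $\|\cdot\|$ is the spatial $L^2$ norm. If $U\in L^2([0,1]\times\T^d)$ is divergence free and $\nu>0$, there is one bounded solution in $L^2([0,1];H^1)$ (see \cite{BCC}), and it satisfies
\begin{equation}\label{eq:energy}
\mathcal E_\nu:=\nu\int_0^1\|\nabla f^\nu(t)\|^2\dd t=\frac12\|f_0\|^2-\frac12\|f^\nu(1)\|^2.
\end{equation}
We say that $U$ \emph{dissipates $f_0$ anomalously} if $\limsup_{\nu\to0}\mathcal E_\nu>0$. This requires a failure of well-posedness, forward or backward in time, for the transport equation
\begin{equation}\label{eq:transport}
\partial_tf+U\cdot\nabla f=0.
\end{equation}
In particular, it cannot happen for Sobolev fields \cite{DL} or for fields with an Osgood modulus of continuity.

The first deterministic example is due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}. Later constructions reached the Obukhov--Corrsin regularity \cite{CCS}, continuous energy decay \cite{AV}, all H\"older exponents at once \cite{EL}, and total dissipation \cite{HR}. Liss, Luan and Tan \cite{LLT} recently settled how smooth an example can be: one exists for every concave modulus of continuity that fails the Osgood condition.

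These velocity fields are designed with care. Turbulence theory predicts more, namely that a rough flow dissipates anomalously without being tuned. This leads to a second threshold problem.

\medskip
\begin{center}
\emph{At which regularity does a typical velocity field dissipate anomalously?}
\end{center}
\medskip

\noindent Answers are known for particular random models, such as the Kraichnan model \cite{Rowan}, the model of Fefferman and Mayboroda \cite{FM}, and the autonomous fields of \cite{BBDM,CHR}. We answer the question for the full H\"older spaces. The main step is a well-posedness theorem that needs only half a derivative and no structure on the field.

\begin{theorem}\label{thm:main}
Let $s>1/2$ and let $u\in L^2([0,1];H^s(\T^d))$ be divergence free. For almost every $V\in\R^d$, the velocity $U=u+V$ has the following property. For every $f_0\in L^\infty(\T^d)$, equation \eqref{eq:transport} has exactly one bounded solution with datum $f_0$, and $\lim_{\nu\to0}\mathcal E_\nu=0$.
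\end{theorem}

Adding $V$ is not a change of frame. The field $u+V$ carries particles that settle or swim through the fluid at velocity $V$. Theorem~\ref{thm:main} shows that every example smoother than $C^{1/2}$, including those of \cite{EL,LLT} close to the Lipschitz class, is destroyed by almost every uniform drift, however small.

Below one half the situation is reversed. Let $\cX^\alpha$ be the Banach space of divergence-free fields in $L^\infty([0,1];C^\alpha(\T^d))$.

\begin{theorem}\label{thm:below}
Let $0<\alpha<1/2$. There is a random field $w$, taking values in a compact subset of $\cX^\alpha$, with the following property. For every $u\in\cX^\alpha$ and every $f_0\in L^\infty(\T^d)$ whose level sets have measure zero, $u+w$ almost surely dissipates $f_0$ anomalously.
\end{theorem}

Every nonconstant trigonometric polynomial is an admissible datum. Taking $u$ constant and using Fubini's theorem, we find $w\in\cX^\alpha$ such that $w+V$ dissipates $\cos x_1$ anomalously for almost every $V$. Hence Theorem~\ref{thm:main} fails for every $s<1/2$.

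A Borel subset $S$ of a Banach space is \emph{shy} if some compactly supported probability measure vanishes on all translates of $S$, and \emph{prevalent} if its complement is shy \cite{HSY}. Since $\mathcal E_\nu$ is continuous in $(\nu,U)$, the sets below are Borel, and the two theorems combine as follows.

\begin{corollary}\label{cor:dichotomy}
Let $f_0\in L^\infty(\T^d)$ have level sets of measure zero. The set of fields in $\cX^\alpha$ that dissipate $f_0$ anomalously is prevalent if $0<\alpha<1/2$ and shy if $1/2<\alpha<1$.
\end{corollary}

\begin{remark}
We do not treat the endpoint $1/2$. Also, Theorem~\ref{thm:below} gives dissipation along a sequence of diffusivities, whereas the example of \cite{LLT} satisfies $\liminf_{\nu\to0}\mathcal E_\nu>0$.
\end{remark}

Our proof of Theorem~\ref{thm:main} regards $V$ as a kinetic variable, and it still works when $V$ is changed by a force. Champagnat and Jabin \cite{CJ} showed that Newton's equation has a unique flow for bounded, time-independent forces in $H^{3/4}$. We lower the exponent to $1/2$ and allow arbitrary dependence on time.

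\begin{theorem}\label{thm:newton}
Let $d\ge1$, $s>1/2$ and $F\in L^\infty([0,1]\times\T^d)\cap L^2([0,1];H^s(\T^d))$. Then the system $\dot X=V$, $\dot V=F(t,X)$ has a unique regular Lagrangian flow. For every nonnegative $f_0\in L^1\cap L^\infty(\T^d\times\R^d)$, the equation $\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0$ has a unique nonnegative solution in $L^\infty([0,1];L^1\cap L^\infty)$.
\end{theorem}

Here a regular Lagrangian flow assigns a solution to almost every initial point, in such a way that the image of Lebesgue measure at each time has uniformly bounded density.

\subsection{Main ideas and comparison with earlier work}

The part of $u$ at length scale $r$ has gradient of size $r^{s-1}$. It can separate particles efficiently only if it moves along with them, and it can do so only for a few values of $V$ at a time. For straight trajectories this is the velocity averaging lemma \cite{GLPS}, which gains a factor $r^{1/2}$ in the mean square over $V$. The accumulated strain is then $r^{s-1/2}$, which is summable over dyadic scales exactly when $s>1/2$.

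The difficulty is that trajectories are not straight. At resolution $r$ they can be compared with a simple flow only for a time of order $r^{1-s}$, and adding up estimates over such intervals loses a power of $r$. We instead prove an averaging lemma along the flow of the coarser scales, valid on those trajectories whose accumulated strain is small (Lemma~\ref{lem:average}). It gives almost the full gain, so it shows that the next scale also contributes little strain. An induction on scales then yields a Lipschitz estimate for the flow outside a small set, in the spirit of Crippa and De Lellis \cite{CDL}. Controlling a perturbed trajectory through time integrals of the field is the idea behind the nonlinear Young theory of Catellier and Gubinelli \cite{CG}. The passage to uniqueness adapts arguments of Davie \cite{Davie} and Shaposhnikov \cite{Sh}.

The exponent $1/2$ has appeared in two related settings. Colombo, Hess-Childs and Rowan \cite{CHR} prove almost sure well-posedness above $C^{1/2}$, away from zeros, for autonomous random fields with a multiscale finite range decomposition, and give ill-posed examples below it. Gerencs\'er \cite{Ge} and Galeati and Gerencs\'er \cite{GG} restore uniqueness for a given H\"older field by adding a fractional Brownian motion to the trajectories. With Hurst index slightly above one, their results already imply that non-uniqueness is shy in $\cX^\alpha$ for $\alpha>1/2$. Both approaches use fresh randomness at every scale. In Theorem~\ref{thm:main} the only randomness is one vector in $\R^d$, and the field need not be continuous. Cancellation along rough kinetic trajectories is also the mechanism of \cite{CJ,JM}.

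For Theorem~\ref{thm:below} we use shears with random phases, as in \cite{LLT}, but we run all scales simultaneously. The unknown field $u$ is much stronger than their net effect, so the Fourier mass of the scalar cannot be tracked. We follow the $L^2$ norm of the two-point density, as Rowan does for the Kraichnan model \cite{Rowan}. No incompressible field can increase this norm, and each random shear decreases it.

Section~\ref{sec:setup} contains the perturbation theory of trajectories. Section~\ref{sec:lipschitz} derives the Lipschitz estimate from the averaging lemma, which is proved in Section~\ref{sec:average}. Theorems~\ref{thm:main} and~\ref{thm:newton} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:below} in Section~\ref{sec:below}.

\section{The kinetic system and perturbation of trajectories}\label{sec:setup}

To treat Theorems~\ref{thm:main} and~\ref{thm:newton} together, we study
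\begin{equation}\label{eq:system}
\dot X=V+u(t,X),\qquad \dot V=F(t,X),\qquad \operatorname{div}u=0,
\end{equation}
on $\T^d\times\R^d$, and we write $b=(u,F)$. We may assume $s<1$. Fix $\beta\in(0,1/2)$ and $c>0$ such that
\begin{equation}\label{eq:exponents}
s+\frac{\beta}{1+c}\ge1+c.
\end{equation}
This is where $s>1/2$ is used. Through Section~\ref{sec:main}, constants depend on $d,s,\beta,c$, with further dependence shown by subscripts.

Call a field \emph{polynomial} if it is a trigonometric polynomial in $x$ with coefficients in $L^2([0,1])$. If $b$ is polynomial, the flow of \eqref{eq:system} consists of smooth, measure-preserving diffeomorphisms. Labeling a trajectory by its state at any one time then defines the same measure $\mathrm da$ on trajectories, and
\begin{equation}\label{eq:invariance}
\int_{\{|V_t|\le R\}}|g(X_t)|^2\dd a\le CR^d\|g\|^2\qquad\text{for all }g\in L^2(\T^d).
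\end{equation}

\subsection{Norms along a trajectory}
For an interval $I=[t_0,t_0+T]\subset[0,1]$, a function $h\in L^2(I)$ and a path $z:I\to\mathbb C^d$, set
\[
\|h\|_I=T\,\bigl\|\mathbf 1_{(0,1)}\,h(t_0+T\,\cdot)\bigr\|_{H^{-\beta}(\R)},\qquad
|z|_I=C_0\max_i\|z_i(t_0+T\,\cdot)\|_{H^{1-\beta}(0,1)}.
\]
Since $\beta<1/2<1-\beta$, the following hold with suitable constants $C_0,A\ge1$, for all $\tau\in I$ and all intervals $J\subset I$:
\begin{gather}
\sup_I|z|\le|z|_I,\qquad \|z_ih\|_I\le|z|_I\|h\|_I,\qquad \Bigl|\int_\tau^{\,\cdot}h\Bigr|_I\le C\|h\|_I,\qquad \|h\|_J\le A\|h\|_I,\label{eq:norms}\\
\|h\|_I^2\le C\sum_{J}\Bigl(\frac{|J|}{|I|}\Bigr)^{2\beta-1}\Bigl|\int_Jh\Bigr|^2.\label{eq:haar}
\end{gather}
The last sum runs over the intervals obtained from $I$ by repeated bisection, including $I$. By scaling it suffices to take $I=[0,1]$. The inequalities are then standard: $H^{1-\beta}$ embeds in $L^\infty$, its elements and the indicators of intervals multiply $H^{\pm\beta}$, and the Haar coefficients characterize $H^{-\beta}$.

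For a polynomial field $g$, a real path $X$ and $\rho>0$, define
\[
M_I(g,X,\rho)=\sum_{\mu\in\N_0^d}\frac{\rho^{|\mu|}}{\mu!}\,\|\partial^\mu g(\cdot,X)\|_I,\qquad
L_I(g,X,\rho)=\sum_{i=1}^dM_I(\partial_ig,X,\rho).
\]
Thus $L_I$ measures the strain accumulated in a tube of radius $\rho$ around $X$. Since $L_I=\partial_\rho M_I$,
\begin{equation}\label{eq:cauchy}
L_I(g,X,\rho)\le\rho^{-1}M_I(g,X,2\rho).
\end{equation}
Expanding $g$ in its Taylor series and using \eqref{eq:norms} gives, for real $z$,
\begin{equation}\label{eq:shift}
M_I(g,X+z,\rho)\le M_I(g,X,\rho+|z|_I),\qquad L_I(g,X+z,\rho)\le L_I(g,X,\rho+|z|_I).
\end{equation}
In the same way, for complex paths with $|z|_I,|z'|_I\le\rho$,
\begin{equation}\label{eq:lip}
\|g(\cdot,X+z)-g(\cdot,X+z')\|_I\le L_I(g,X,\rho)\,|z-z'|_I.
\end{equation}

\subsection{Nearby trajectories}
In a tube of small strain, relative motion is almost free.

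\begin{lemma}\label{lem:tube}
There is $\eps_0>0$ with the following property. Let $b$ be polynomial, and let $(X,V)$ be a real path on $I$ with $(\dot X-V,\dot V)=b(t,X)-e(t)$, where $e\in L^2(I)$. Let $\tau\in I$ and $y,\eta\in\mathbb C^d$ satisfy
\[
L:=L_I(b,X,\rho)\le\eps_0,\qquad \delta:=|y|+|I||\eta|+\|e\|_I\le\eps_0\rho.
\]
Then the solution $(X+z,V+\zeta)$ of \eqref{eq:system} with $(z_\tau,\zeta_\tau)=(y,\eta)$ exists on $I$, is holomorphic in $(y,\eta)$, and satisfies
\begin{equation}\label{eq:tube}
|z|_I\le C\delta,\qquad |z-y-(t-\tau)\eta|_I+|\zeta-\eta|_I\le C\bigl(L\delta+\|e\|_I\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $q=(q_1,q_2)=b(\cdot,X+z)-b(\cdot,X)+e$. The equations are
\[
\zeta=\eta+\int_\tau^tq_2,\qquad z=y+(t-\tau)\eta+\int_\tau^tq_1+\int_\tau^t\!\!\int_\tau^{t'}q_2.
\]
By \eqref{eq:norms}, each integral has $|\cdot|_I$ norm at most $C\|q\|_I$. By \eqref{eq:lip}, $\|q\|_I\le L|z|_I+\|e\|_I$, and $z\mapsto q$ is $L$-Lipschitz on the ball $|z|_I\le\rho$. For small $\eps_0$, the equation for $z$ is therefore a contraction on this ball. The fixed point satisfies \eqref{eq:tube} and is a uniform limit of holomorphic iterates.
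\end{proof}

\section{A Lipschitz estimate outside a small set}\label{sec:lipschitz}

The following averaging lemma is the heart of the argument. We postpone its proof to Section~\ref{sec:average}.

\begin{lemma}\label{lem:average}
There is $\eps_1>0$ with the following property. Let $b$ be polynomial, $0<\ell\le1$ and $R\ge1$. Let $\cG$ be the set of trajectories of \eqref{eq:system} with
\[
L_I(b,X,\ell)\le\eps_1,\qquad\sup_I|V|\le R.
\]
Let $g$ be a real polynomial field. If $\ell<1$, assume that all its frequencies satisfy $|k|\ge\ell^{-1-c}$. Then
\begin{equation}\label{eq:average}
\int_{\cG}\|g(\cdot,X)\|_I^2\dd a\le C_R\,|I|^{1-2\beta}\ell^{2\beta}\int_I\|g(t)\|^2\dd t.
\end{equation}
\end{lemma}

Now let $b\in L^2([0,1];H^s)$. Set $b_0=0$, and for $j\ge1$ let $b_j$ be the projection of $b$ onto frequencies $|k|\le2^j$. Write $w_j=b_j-b_{j-1}$ and $r_j=2^{-j}$. Let $\Phi^j_I$ be the flow map of $b_j$ across the interval $I$. On phase space we use the metric $\operatorname{dist}=d_{\T^d}(x,\tilde x)+|v-\tilde v|$, and we put $\Omega_R=\T^d\times\{|v|\le R\}$.

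\begin{proposition}\label{prop:lipschitz}
There are $\kappa,T_0,C_1>0$ with the following property. For every $R\ge1$ and every dyadic interval $I$ with $|I|\le T_0$, there is a Borel set $B_I\subset\Omega_R$ with
\begin{equation}\label{eq:bad}
|B_I|\le C_R\,|I|^\kappa\int_I\|b(t)\|_{H^s}^2\dd t,
\end{equation}
such that every $\Phi_I^j$ is $(1+C_1|I|^\kappa)$-Lipschitz on $\Omega_R\setminus B_I$.
\end{proposition}

\begin{proof}
Let $\kappa=(1-2\beta)/3$ and $\theta=|I|^\kappa$. We take $T_0$ so small that $\theta$ is below all the constants that appear. For $a\in\Omega_R$, let $(X^j,V^j)$ be the trajectory of $b_j$ that starts from $a$ at the left endpoint of $I$. For $j\ge1$, put $j'=\lfloor(j-1)/(1+c)\rfloor$. Then
\begin{equation}\label{eq:jprime}
0\le j'<j,\qquad r_{j'}\le4r_j^{1/(1+c)},\qquad r_{j'+1}^{1+c}\le2r_j,\qquad r_{j'}^{-1-c}\le2^{j-1}.
\end{equation}
Call $a$ \emph{$j$-good} if
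\[
M_I(w_k,X^{k'},5r_k)\le\theta r_k^{1+c}\qquad\text{for all }1\le k\le j.
\]
Let $B_I$ be the set of points that fail to be $j$-good for some $j$.

\smallskip
\emph{Step 1: good points accumulate little strain.} We claim that if $a$ is $j$-good, then for $1\le i\le j$,
\begin{equation}\label{eq:induction}
|X^i-X^{i-1}|_I+|V^i-V^{i-1}|_I\le C_2\theta r_i^{1+c},\qquad L_I(b_i,X^i,r_i)\le C_2\theta.
\end{equation}
Suppose this holds for all indices below $i$. For $1\le k\le i$, summing the first bound and using \eqref{eq:jprime} gives
\[
|X^{i-1}-X^{k'}|_I\le2C_2\theta r_{k'+1}^{1+c}\le r_k.
\]
Hence $M_I(w_k,X^{i-1},4r_k)\le\theta r_k^{1+c}$ by \eqref{eq:shift}. By \eqref{eq:cauchy},
\[
L_I(b_i,X^{i-1},2r_i)\le\sum_{k\le i}L_I(w_k,X^{i-1},2r_k)\le\theta\sum_{k\ge1}r_k^c.
\]
Apply Lemma~\ref{lem:tube} to the field $b_i$ and the path $(X^{i-1},V^{i-1})$, with $\rho=2r_i$, $y=\eta=0$ and $e=w_i(\cdot,X^{i-1})$. Since $\|e\|_I\le\theta r_i^{1+c}$, we obtain the first bound in \eqref{eq:induction}. The second follows from \eqref{eq:shift}. The constant $C_2$ depends only on $\sum_kr_k^c$ and on Lemma~\ref{lem:tube}, so the induction closes.

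\smallskip
\emph{Step 2: most points are good.} If $a$ is $(j-1)$-good, then \eqref{eq:induction} gives $L_I(b_{j'},X^{j'},r_{j'})\le\eps_1$ and $|V^{j'}|\le R+1$. By \eqref{eq:jprime}, Lemma~\ref{lem:average} applies to the flow of $b_{j'}$ with $\ell=r_{j'}$ and $g=\partial^\mu w_j$. Since $\|\partial^\mu w_j\|\le r_j^{-|\mu|}\|w_j\|$, Minkowski's inequality and then \eqref{eq:exponents} give
\begin{align*}
\int_{\{(j-1)\text{-good}\}}M_I(w_j,X^{j'},5r_j)^2\dd a
&\le C_R|I|^{1-2\beta}r_{j'}^{2\beta}\int_I\|w_j\|^2\dd t\\
&\le C_R|I|^{3\kappa}r_j^{2+2c}\int_I\|w_j\|_{H^s}^2\dd t.
\end{align*}
By Chebyshev's inequality, the points that are $(j-1)$-good but not $j$-good have measure at most $C_R|I|^\kappa\int_I\|w_j\|^2_{H^s}\dd t$. Summing in $j$ proves \eqref{eq:bad}.

\smallskip
\emph{Step 3: the Lipschitz bound.} Let $a,\tilde a\in\Omega_R\setminus B_I$ be at distance $\delta$. Let $i$ be the largest index in $\{1,\dots,j\}$ with $\delta\le\eps_0r_i$, and let $i=0$ if there is none. By \eqref{eq:induction} and Lemma~\ref{lem:tube}, or directly if $i=0$,
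\[
\operatorname{dist}(\Phi^i_Ia,\Phi^i_I\tilde a)\le(1+|I|+C\theta)\delta.
\]
If $i<j$, then $\delta>\eps_0r_{i+1}$. By \eqref{eq:induction}, replacing $\Phi_I^i$ with $\Phi_I^j$ moves each of the two points by at most $C\theta r_{i+1}\le C\theta\delta$. Since $|I|\le\theta$, the proof is complete.
\end{proof}

\section{Proof of the averaging lemma}\label{sec:average}

For free transport, the values of $g$ at two well-separated times are almost orthogonal after integration in the velocity. To use this on $\cG$ we need a smooth cutoff. A cutoff adapted to a time interval $J$ varies in velocity at scale $\ell/|J|$, so it only allows us to compare times whose distance is not much smaller than $|J|$. We therefore subdivide time in finitely many stages, with a new cutoff at each stage.

\subsection{Reduction to a recursion}
We may assume that $g$ is scalar. Put $m_*=1+\lceil2/c\rceil$ and $\eps_1=A^{-m_*}\eps_2$, where $\eps_2\le\eps_0$ is a small constant. For an interval $J\subset I$ and $1\le m\le m_*$, let $\cG_m(J)$ be the set of trajectories with
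\[
L_J(b,X,2^{-m}\ell)\le A^m\eps_1,\qquad\sup_J|V|\le R+m,
\]
and set
\[
Q_m(J)=\int_{\cG_m(J)}\Bigl|\int_Jg(t,X_t)\dd t\Bigr|^2\dd a.
\]
By \eqref{eq:norms}, $\cG\subset\cG_1(J)$. The Cauchy--Schwarz inequality and \eqref{eq:invariance} give
\begin{equation}\label{eq:trivial}
Q_m(J)\le C_R|J|\int_J\|g\|^2\dd t.
\end{equation}
Suppose that $|J|>\ell$ and $m<m_*$. Divide $J$ into $n=\lceil\ell^{-c/2}\rceil$ consecutive intervals $J_k$ of equal length. We will prove that
\begin{equation}\label{eq:recursion}
Q_m(J)\le3\sum_{k=1}^nQ_{m+1}(J_k)+C_R\,\ell\int_J\|g\|^2\dd t.
\end{equation}
After at most $m_*-1$ subdivisions, all intervals have length at most $\ell$. Hence \eqref{eq:trivial} and \eqref{eq:recursion} imply
\[
Q_1(J)\le C_R\min(\ell,|J|)\int_J\|g\|^2\dd t\qquad\text{for every }J\subset I.
\]
Inserting this into \eqref{eq:haar} proves \eqref{eq:average}, because the sum of $T^{2\beta-1}\min(\ell,T)$ over $T=2^{-k}|I|$, $k\ge0$, is at most $C\ell^{2\beta}$.

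\subsection{The cutoff}
Label trajectories by their state $(x,v)$ at the left endpoint of $J$, and use the scaled coordinates $(x/\ell,|J|v/\ell)$. By mollifying an indicator function, we find $0\le\chi\le1$ that equals one on $\cG_m(J)$, is supported within scaled distance $c_1$ of this set, and has bounded scaled derivatives of each order. Here $c_1>0$ is a small constant.

By Lemma~\ref{lem:tube}, each trajectory $(X,V)$ in the support of $\chi$ is close to some $(\bar X,\bar V)\in\cG_m(J)$:
\[
|X-\bar X|_J\le2^{-m-1}\ell,\qquad\sup_J|V-\bar V|\le1.
\]
The second bound uses $|J|>\ell$. By \eqref{eq:shift} and \eqref{eq:norms},
\begin{equation}\label{eq:support}
\operatorname{supp}\chi\subset\cG_{m+1}(J')\qquad\text{for every interval }J'\subset J.
\end{equation}
Let $\Gamma_k=\int_{J_k}g(t,X_t)\dd t$. Expanding the square and using \eqref{eq:support} for equal or adjacent indices, we obtain
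\begin{equation}\label{eq:expand}
Q_m(J)\le\int\chi\Bigl|\sum_k\Gamma_k\Bigr|^2\dd a\le3\sum_kQ_{m+1}(J_k)+\sum_{|k-k'|\ge2}\Bigl|\int\chi\,\Gamma_k\Gamma_{k'}\dd a\Bigr|.
\end{equation}

\subsection{Separated times}
To deduce \eqref{eq:recursion} from \eqref{eq:expand}, it suffices to show that
\begin{equation}\label{eq:far}
\Bigl|\int\chi\,g(\tau,X_\tau)\,g(t,X_t)\dd a\Bigr|\le C_R\,\ell\,\|g(\tau)\|\,\|g(t)\|
\end{equation}
whenever $\tau,t\in J$ and $t-\tau\ge|J|/n$.

Relabel trajectories by $(x,v)=(X_\tau,V_\tau)$. By \eqref{eq:support}, we can apply Lemma~\ref{lem:tube} twice around each point in the support of $\chi$, with $y=0$ and $e=0$.

First apply it on $J$. The scaled state at the left endpoint of $J$ is holomorphic in $v$, with bounded oscillation, on a ball of radius comparable to $\ell/|J|$. Cauchy's estimates and the chain rule give
\begin{equation}\label{eq:chi}
|\partial_v^\mu\chi|\le C_\mu(|J|/\ell)^{|\mu|}.
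\end{equation}
Next apply it on $[\tau,t]$. The map $v\mapsto X_t$ is holomorphic on a ball of radius comparable to $\ell/(t-\tau)$. On half of this ball, \eqref{eq:tube} and Cauchy's estimates give
\[
|\partial_vX_t-(t-\tau)\,\mathrm{Id}|\le C\eps_2(t-\tau).
\]
For small $\eps_2$, the matrix $\partial_vX_t$ is invertible there. Therefore, on the support of $\chi$,
\begin{equation}\label{eq:inverse}
\bigl|\partial_v^\mu(\partial_vX_t)^{-1}\bigr|\le\frac{C_\mu}{t-\tau}\,(|J|/\ell)^{|\mu|}.
\end{equation}

The operator $\mathcal Z=(\partial_vX_t)^{-\mathsf T}\nabla_v$ satisfies $\mathcal Z[h(X_t)]=(\nabla h)(X_t)$ for every smooth $h$. Fix an integer $p\ge1/c$. By the assumption on the frequencies of $g$, we can write
\[
g(t)=\Delta^pg_*,\qquad\|g_*\|\le\ell^{2p(1+c)}\|g(t)\|.
\]
Then $g(t,X_t)=(\mathcal Z\cdot\mathcal Z)^p[g_*(X_t)]$. We integrate by parts $2p$ times in $v$, noting that $g(\tau,X_\tau)=g(\tau,x)$ does not depend on $v$. By \eqref{eq:chi} and \eqref{eq:inverse}, each integration costs a factor $C|J|/(\ell(t-\tau))\le Cn/\ell$. The left-hand side of \eqref{eq:far} is thus at most
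\[
C(n/\ell)^{2p}\int_{\operatorname{supp}\chi}|g(\tau,X_\tau)|\,|g_*(X_t)|\dd a\le C_R\,(n\ell^c)^{2p}\,\|g(\tau)\|\,\|g(t)\|,
\]
where we used \eqref{eq:invariance} and \eqref{eq:support}. Since $n\ell^c\le2\ell^{c/2}$ and $pc\ge1$, this proves \eqref{eq:far} and Lemma~\ref{lem:average}.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:newton}}\label{sec:main}

We use Ambrosio's superposition principle \cite[Theorem~3.4]{AC}. It states that a weakly continuous family of probability measures $\mu_t$ solving $\partial_t\mu+\operatorname{div}(\mathbf b\mu)=0$, with $\iint|\mathbf b|/(1+|z|)\dd\mu_t(z)\dd t<\infty$, is the family of laws of a random absolutely continuous integral curve of $\mathbf b$. Weak solutions are always taken weakly continuous in time.

By \eqref{eq:bad}, the sum of $|B_I|$ over all dyadic $I$ with $|I|\le T_0$ is finite. By Tonelli's theorem, almost every $V\in\R^d$ therefore satisfies
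\begin{equation}\label{eq:slices}
\sum_I\bigl|\{x:(x,V)\in B_I\}\bigr|<\infty\qquad\text{for every }R\in\N.
\end{equation}

\begin{lemma}\label{lem:comparison}
Let $Y=(X,V)$ be a random absolutely continuous solution of \eqref{eq:system} on $[0,1]$. Assume one of the following.
\begin{itemize}
\item[(a)] The laws of $Y_t$ have densities bounded by a constant $K$.
\item[(b)] $F=0$, $V$ is a fixed vector satisfying \eqref{eq:slices}, and the laws of $X_t$ have densities bounded by $K$.
\end{itemize}
Then $\Phi^j_{[0,t]}(Y_0)\to Y_t$ in probability as $j\to\infty$, for every dyadic rational $t\in(0,1]$.
\end{lemma}

\begin{proof}
Fix $R\in\N$, an index $j$, and a power of two $T\le T_0$ with $t/T\in\N$. Let $\Sigma(T)$ be the sum of $|B_I|$ over $|I|\le T$, with the slices in \eqref{eq:slices} replacing $B_I$ in case (b). Then $\Sigma(T)\to0$ as $T\to0$. For $J=[\tau,\tau']$, put
\[
e(J)=\operatorname{dist}\bigl(Y_{\tau'},\Phi_J^j(Y_\tau)\bigr),\qquad m(J)=\int_J|b-b_j|(t',X_{t'})\dd t'.
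\]
The Lipschitz constant of $b_j$ is integrable in time. By Gr\"onwall's inequality, there is a power of two $T_j\le T$ such that $e(J)\le Cm(J)$ for all dyadic $J$ of length $T_j$, with $C$ independent of $j$.

Suppose that $J$ is split into consecutive intervals $J'$ and $J''$, with $J''$ dyadic and $|J''|\le T$. If the two points
\begin{equation}\label{eq:points}
Y_{\min J''}\qquad\text{and}\qquad\Phi^j_{J'}(Y_{\min J})
\end{equation}
lie in $\Omega_R\setminus B_{J''}$, then Proposition~\ref{prop:lipschitz} gives
\begin{equation}\label{eq:split}
e(J)\le e(J'')+(1+C_1|J''|^\kappa)\,e(J').
\end{equation}
We use two kinds of splittings. A dyadic interval with $T_j<|J|\le T$ is split into halves, and $J=[0,kT]$ with $k\ge2$ is split so that $|J''|=T$. Each dyadic interval occurs at most once as $J''$. Since the maps $\Phi^j$ preserve measure, both points in \eqref{eq:points} have densities bounded by $K$. The probability that one of them lies in $B_{J''}$ for some splitting is therefore at most $2K\Sigma(T)$.

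Assume that this does not happen, that $\sup|V|\le R-1$, and that $C_T\,m([0,1])\le1$, where
\[
C_T=C(1+C_1)^{1/T}\prod_{k\ge0}(1+C_12^{-\kappa k}).
\]
Applying \eqref{eq:split} in order of increasing $|J|$ gives $e(J)\le C_Tm(J)\le1$ for all these intervals. At each stage, the bound $e(J')\le1$ ensures that both points in \eqref{eq:points} belong to $\Omega_R$. In particular, $e([0,t])\le C_T\,m([0,1])$.

Finally, the density bound gives
\[
\E\bigl[m([0,1]);\,\sup|V|\le R\bigr]\le C_{K,R}\,\|b-b_j\|_{L^2_{t,x}}\to0.
\]
We conclude by letting $j\to\infty$, then $T\to0$, and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F=0$. Almost every $V$ satisfies \eqref{eq:slices} for the field $u$, while $-V$ satisfies it for the reversed field $-u(1-t,x)$. Fix such a $V$.

Let $f$ be a bounded solution of \eqref{eq:transport}. After adding a constant and normalizing, $f(t)$ is a probability density. By superposition it is the law of $X_t$, where $X$ is a random integral curve of $u+V$. Lemma~\ref{lem:comparison}(b) identifies $f(t)$, for dyadic $t$, as the limit of the images of $f_0$ under the truncated flows. This proves uniqueness.

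Now let $X$ be a random integral curve representing the constant solution $1$. For $f_0\in L^\infty$, the function
\[
f(t,x)=\E[f_0(X_0)\mid X_t=x]
\]
is a bounded solution, and hence the only one. By Lemma~\ref{lem:comparison}(b) for the reversed curve, $X_0$ is almost surely a function of $X_1$. Consequently $\|f(1)\|=\|f_0\|$.

The solutions $f^\nu$ of \eqref{eq:ADE}, $\nu\le1$, are uniformly bounded and weakly equicontinuous in time. Every limit point as $\nu\to0$ solves \eqref{eq:transport}, so $f^\nu(1)\rightharpoonup f(1)$. It follows that $\liminf_{\nu\to0}\|f^\nu(1)\|\ge\|f_0\|$, and \eqref{eq:energy} gives $\mathcal E_\nu\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:newton}]
Take $u=0$. Solutions exist by mollifying $F$ and passing to a weak limit. Since $F$ is bounded, every solution in the stated class conserves mass, and the superposition principle applies to it. Lemma~\ref{lem:comparison}(a) then gives uniqueness as above.

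Choose an everywhere positive, bounded probability density $f_0$, and let $Y$ represent the corresponding solution. By Lemma~\ref{lem:comparison}(a) and continuity of paths, $Y_t=\Phi_t(Y_0)$ for a deterministic map $\Phi$. For dyadic $t$, the map $\Phi_t$ is the limit, locally in measure, of measure-preserving maps. Fatou's lemma shows that the image of Lebesgue measure under $\Phi_t$ has density at most one, first for dyadic $t$ and then for all $t$. Thus $\Phi$ is a regular Lagrangian flow. If $\Phi'$ is another one, the lemma applies to $\Phi'_t(Y_0)$ and shows that $\Phi'=\Phi$ almost everywhere.
\end{proof}

\section{Proof of Theorem~\ref{thm:below}}\label{sec:below}

In this section, constants may depend on $d$, $\alpha$ and $\|u\|_{\cX^\alpha}$, but never on $\nu$.

\subsection{The random shears}
Choose $\gamma>0$ so small that $\lambda:=1-2\alpha-4\gamma-4\gamma/\alpha>0$. For $n\ge1$, set
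\[
N_n=2^n,\qquad\Lambda_n=\lceil N_n^{1+\gamma}\rceil,\qquad a_n=N_n^{-\alpha-2\gamma},\qquad h_n=2^{-\lceil(1+4\gamma/\alpha)n\rceil}.
\]
Dropping the index $n$, these choices give
\begin{equation}\label{eq:parameters}
a\Lambda^\alpha+h\Lambda\le CN^{-\gamma},\qquad h^{1+\alpha}\Lambda+ah^2\Lambda^2\le CN^{-\gamma}ahN,\qquad a^2hN^2\simeq N^\lambda.
\end{equation}

A \emph{step of level $n$} is a pair $(n,I)$, where $I$ is a dyadic interval of length $h_n$. To each step we attach independent, uniformly distributed variables $j\in\Z/d\Z$, $k\in\{1,\dots,\Lambda_n\}$ and $\phi\in[0,2\pi]$. Define
\[
w_{n,I}(x)=a_n\cos(kx_{j+1}+\phi)\,e_j,\qquad w(t,x)=\sum_{(n,I)}\mathbf 1_I(t)\,w_{n,I}(x).
\]
By \eqref{eq:parameters}, level $n$ has norm at most $CN_n^{-\gamma}$ in $\cX^\alpha$. Hence $w$ is a continuous function on the compact product space of all the variables, and its range is compact. The reversed field $-w(1-t,x)$ has the same law as $w$.

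\begin{proposition}\label{prop:pair}
Let $u\in\cX^\alpha$ and $\nu>0$. Let $X$ and $X'$ solve $\mathrm dX=(u+w)(t,X)\dd t+\sqrt{2\nu}\dd B$, with independent Brownian motions and a common, uniformly distributed starting point. Then the law of $(X_1,X_1')$, averaged over $w$, has a density whose $L^2(\T^{2d})$ norm is at most $C$.
\end{proposition}

\subsection{Averaging over completed steps}
Write $Z=(x,y)\in\T^{2d}$ and $\mathbf U(t,Z)=((u+w)(t,x),(u+w)(t,y))$. Let $g$ solve
\begin{equation}\label{eq:pairPDE}
\partial_tg+\mathbf U\cdot\nabla g=\nu\Delta g,\qquad g(0,x,y)=\rho(x-y),
\end{equation}
where $\rho$ is a smooth probability density. It suffices to bound $\|\E g(1)\|$ independently of $\rho$. Indeed, the diffusion has the Feller property, so we may then let $\rho$ tend to a Dirac mass.

Call a level $n$ \emph{active} if $\nu N_n^2<N_n^\lambda$. There are finitely many active levels, and $\nu\le Ch_n$ for each of them. Define a random function $G(t)$ as follows. It starts from $g(0)$ and evolves by \eqref{eq:pairPDE}, except that at the end of each active step it is replaced by its average over the variables of that step. When several steps end together, we average from the finest to the coarsest. We take $G$ to be right continuous.

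By linearity and independence, $\E G(1)=\E g(1)$. Moreover, $G\ge0$ and both marginals of $G$ are uniform. Put $E(t)=\E\|G(t)\|^2$. Averaging over a step $(n,I)$ lowers $E$ by
\[
D_{n,I}=\E\|G^--\E_{n,I}G^-\|^2,
\]
where $G^-$ is the state just before this averaging and $\E_{n,I}$ integrates over the variables of the step. Thus $E$ is nonincreasing, and for every interval $J=[\tau,t]$,
\begin{equation}\label{eq:budget}
\sum_{\substack{(n,I)\text{ active}\\ I\subset J}}D_{n,I}+2\nu\int_J\E\|\nabla G\|^2\le E(\tau).
\end{equation}
Let $\Pi_n$ be the projection onto frequencies $(p,q)\in\Z^{2d}$ with $N_n/2<|(p,q)|\le N_n$.

\begin{lemma}\label{lem:step}
For every active step $(n,I)$ with left endpoint $\tau$,
\[
\int_I\E\|\Pi_nG(t)\|^2\dd t\le CN_n^{-\lambda}D_{n,I}+CN_n^{-\gamma}h_nE(\tau).
\]
\end{lemma}

\begin{proof}
We drop the index $n$ and write $G_0=G(\tau)$, which is independent of all steps whose intervals lie in $I$. Let $Z_t$ be the diffusion with drift $\mathbf U$ that starts from $Z$ at time $\tau$. For every test function $\psi$,
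\begin{equation}\label{eq:dual}
\int G^-\psi=\int G_0(Z)\,\E'\psi(Z_{\tau+h})\dd Z,
\end{equation}
where $\E'$ integrates over the Brownian motion $B$ and over the finer active steps inside $I$. The analogous formula holds for $G(t)$ when $\tau\le t<\tau+h$.

Let $\mathbf w(Z)=(w_{n,I}(x),w_{n,I}(y))$, and define
\[
\bar Z=Z+\int_I(\mathbf U-\mathbf w)(t,Z)\dd t+\sqrt{2\nu}\,(B_{\tau+h}-B_\tau),\qquad
\varrho=Ch+\sqrt{2\nu}\sup_{t\in I}|B_t-B_\tau|.
\]
The law of $\bar Z$ under $\E'$ does not depend on the variables of the step $(n,I)$. The points $Z_t$ and $\bar Z$ lie within distance $\varrho$ of $Z$. Since $\nu\le Ch$, the ratio $\varrho/h$ has uniformly Gaussian tails. The H\"older bound on $\mathbf U$ gives
\[
Z_{\tau+h}=\bar Z+h\,\mathbf w(Z)+O(h\varrho^\alpha).
\]
Let $\psi$ have frequencies at most $2\Lambda$, and put $\Psi_m(Z)=\sup_{|Z'-Z|\le\varrho}|\nabla^m\psi(Z')|$. Taylor's formula yields
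\begin{gather*}
\bigl|\psi(Z_{\tau+h})-\psi(\bar Z)-h\,\mathbf w\cdot\nabla\psi(Z)\bigr|\le Ch\varrho^\alpha\Psi_1(Z)+Cah\varrho\,\Psi_2(Z),\\
\|\Psi_m\|\le Ce^{C\Lambda\varrho}\Lambda^m\|\psi\|\qquad(m=1,2).
\end{gather*}
Let $P$ be the projection onto frequencies at most $2\Lambda$. By \eqref{eq:dual}, duality and \eqref{eq:parameters},
\begin{equation}\label{eq:linearize}
PG^-=\bar G-hP(\mathbf w\cdot\nabla G_0)+\mathcal R,\qquad\|\mathcal R\|\le CN^{-\gamma}ahN\|G_0\|,
\end{equation}
where $\bar G$ does not depend on $(j,k,\phi)$. The simpler bound $|\psi(Z_t)-\psi(Z)|\le\varrho\Psi_1(Z)$ gives in the same way
\begin{equation}\label{eq:slow}
\|\Pi_n(G(t)-G_0)\|\le CN^{-\gamma}\|G_0\|\qquad\text{for }\tau\le t<\tau+h.
\end{equation}

Multiply \eqref{eq:linearize} by $e^{-\ii\phi}$ and average over $\phi$. This removes $\bar G$ and replaces $\mathbf w\cdot\nabla$ with $\frac a2\mathcal L$, where
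\[
\mathcal L=e^{\ii kx_{j+1}}\partial_{x_j}+e^{\ii ky_{j+1}}\partial_{y_j}.
\]
By Bessel's inequality, $\E\|\E_\phi[e^{-\ii\phi}G^-]\|^2\le D_{n,I}$. Therefore
\begin{equation}\label{eq:bessel}
a^2h^2\,\E\|P\mathcal LG_0\|^2\le CD_{n,I}+CN^{-2\gamma}a^2h^2N^2E(\tau).
\end{equation}

It remains to bound the left-hand side from below. With $\xi=ke_{j+1}$, we have
\begin{align*}
\widehat{\mathcal LG_0}(p+\xi,q)&=\ii p_j\widehat G_0(p,q)+\ii q_j\widehat G_0(p+\xi,q-\xi),\\
\widehat{\mathcal LG_0}(p,q+\xi)&=\ii q_j\widehat G_0(p,q)+\ii p_j\widehat G_0(p-\xi,q+\xi).
\end{align*}
Square these identities, sum over the frequencies of $\Pi_n$, and average over $j$ and $k$. The first terms contribute at least $C^{-1}N^2\|\Pi_nG_0\|^2$. For fixed $j$, a given coefficient of $G_0$ occurs in each of the second terms for at most $2N+1$ of the $\Lambda$ values of $k$. Using $|z+z'|^2\ge\frac12|z|^2-|z'|^2$, we get
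\[
\E\|P\mathcal LG_0\|^2\ge C^{-1}N^2\,\E\|\Pi_nG_0\|^2-CN^{2-\gamma}E(\tau).
\]
Together with \eqref{eq:bessel} and $a^2h^2N^2\simeq hN^\lambda$, this gives
\[
h\,\E\|\Pi_nG_0\|^2\le CN^{-\lambda}D_{n,I}+CN^{-\gamma}hE(\tau).
\]
The lemma now follows from \eqref{eq:slow}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Since $G\ge0$ has uniform marginals, for every $p\in\Z^d$,
\[
\sum_q|\widehat G(p,q)|^2=\int\Bigl|\int G(x,y)e^{-\ii p\cdot x}\dd x\Bigr|^2\dd y\le1.
\]
Frequencies up to $N_m$ therefore contribute at most $CN_m^d$ to $E$. Let $J=[\tau,t]$ be a union of dyadic intervals of length $h_m$. For active levels $n>m$ we apply Lemma~\ref{lem:step}. For the other levels $n>m$ we use $\|\Pi_nG\|^2\le4N_n^{-\lambda}\nu\|\nabla\Pi_nG\|^2$. Summing over $n$ and using \eqref{eq:budget}, we obtain
\begin{equation}\label{eq:nash}
E(t)\le\frac1{|J|}\int_JE\le C_3N_m^d+C_3\Bigl(\frac{N_m^{-\lambda}}{|J|}+N_m^{-\gamma}\Bigr)E(\tau).
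\end{equation}

Set $t_m=2\sum_{n\ge m}N_n^{-\lambda/2}$. There is $m_0$, independent of $\nu$ and $\rho$, such that the following hold for $m\ge m_0$. We have $t_m\le1$, the interval $[t_{m+1},t_m]$ contains an admissible $J$ with $|J|\ge N_m^{-\lambda/2}$, and the coefficient of $E(\tau)$ in \eqref{eq:nash} is then at most $2^{-d-1}$. By monotonicity of $E$,
\[
E(t_m)\le C_3N_m^d+2^{-d-1}E(t_{m+1}).
\]
The bound $E(t_m)\le2C_3N_m^d$ holds for all large $m$ because $E(0)<\infty$, and the last inequality propagates it down to $m=m_0$. Hence $\|\E g(1)\|^2\le E(1)\le2C_3N_{m_0}^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Let $X,X'$ be as in Proposition~\ref{prop:pair}, but for the reversed velocity $-(u+w)(1-t,x)$. The proposition applies because the law of $w$ is invariant under reversal. Let $\pi_\nu^w$ be the law of $(X_1,X_1')$ given $w$.

For $U=u+w$, the value $f^\nu(1,x)$ is the mean of $f_0(X_1)$ given $w$ and $X_0=x$. Both marginals of $\pi_\nu^w$ are uniform, so \eqref{eq:energy} becomes the fluctuation--dissipation relation \cite{DE}
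\[
\mathcal E_\nu=\frac14\int|f_0(x)-f_0(y)|^2\dd\pi^w_\nu(x,y).
\]
Let $S_\delta=\{(x,y):|f_0(x)-f_0(y)|\le\delta\}$. Since the level sets of $f_0$ are null, $|S_\delta|\to0$ as $\delta\to0$. Fix a sequence $\nu_k\to0$. By Fatou's lemma and Proposition~\ref{prop:pair},
\[
\E\liminf_{k\to\infty}\pi^w_{\nu_k}(S_\delta)\le C|S_\delta|^{1/2}.
\]
With probability at least $1-2C|S_\delta|^{1/2}$, this lower limit is less than $1/2$, and then $\limsup_k\mathcal E_{\nu_k}\ge\delta^2/8$. Letting $\delta\to0$ shows that $\limsup_{\nu\to0}\mathcal E_\nu>0$ almost surely.
\end{proof}

Corollary~\ref{cor:dichotomy} follows by taking the law of $w$ as the measure when $\alpha<1/2$, and the uniform measure on constant fields $|V|\le1$ when $\alpha>1/2$. In the latter case we use $C^\alpha(\T^d)\subset H^s(\T^d)$ for $1/2<s<\alpha$.

\begin{thebibliography}{99}

\bibitem{AC}
L.~Ambrosio and G.~Crippa. Continuity equations and ODE flows with non-smooth velocity. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 144:1191--1244, 2014.

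\bibitem{AV}
S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE}, 11:2, 2025.

\bibitem{BBDM}
M.~Bagnara, D.~W. Boutros, C.~De Lellis, and S.~Mayboroda. Regularity thresholds for anomalous dissipation and related phenomena in passive scalars. arXiv:2603.11466, 2026.

\bibitem{BCC}
P.~Bonicatto, G.~Ciampa, and G.~Crippa. On the advection-diffusion equation with rough coefficients: weak solutions and vanishing viscosity. \emph{J. Math. Pures Appl.}, 167:204--224, 2022.

\bibitem{CG}
R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.}, 126:2323--2366, 2016.

\bibitem{CJ}
N.~Champagnat and P.-E. Jabin. Well posedness in any dimension for Hamiltonian flows with non BV force terms. \emph{Comm. Partial Differential Equations}, 35:786--816, 2010.

\bibitem{CCS}
M.~Colombo, G.~Crippa, and M.~Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE}, 9:21, 2023.

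\bibitem{CHR}
M.~Colombo, E.~Hess-Childs, and K.~Rowan. Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields. arXiv:2608.05931, 2026.

\bibitem{CDL}
G.~Crippa and C.~De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.}, 616:15--46, 2008.

\bibitem{Davie}
A.~M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, Art. ID rnm124, 2007.

\bibitem{DL}
R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{DEIJ}
T.~D. Drivas, T.~M. Elgindi, G.~Iyer, and I.-J. Jeong. Anomalous dissipation in passive scalar transport. \emph{Arch. Ration. Mech. Anal.}, 243:1151--1180, 2022.

\bibitem{DE}
T.~D. Drivas and G.~L. Eyink. A Lagrangian fluctuation--dissipation relation for scalar turbulence. Part I. \emph{J. Fluid Mech.}, 829:153--189, 2017.

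\bibitem{EL}
T.~M. Elgindi and K.~L. Liss. Norm growth, non-uniqueness, and anomalous dissipation in passive scalars. \emph{Arch. Ration. Mech. Anal.}, 248:120, 2024.

\bibitem{FM}
C.~Fefferman and S.~Mayboroda. Richardson dispersion, anomalous dissipation, and an Obukhov--Corrsin--Yaglom law for a kinematic model of turbulence. arXiv:2611.07694, 2026.

\bibitem{GG}
L.~Galeati and M.~Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. \emph{Forum Math. Sigma}, 13, 2025.

\bibitem{Ge}
M.~Gerencs\'er. Regularisation by regular noise. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 11:714--729, 2023.

\bibitem{GLPS}
F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.}, 76:110--125, 1988.

\bibitem{HR}
E.~Hess-Childs and K.~Rowan. A universal total anomalous dissipator. \emph{Comm. Math. Phys.}, 407:257, 2026.

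\bibitem{HSY}
B.~R. Hunt, T.~Sauer, and J.~A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.}, 27:217--238, 1992.

\bibitem{JM}
P.-E. Jabin and N.~Masmoudi. DiPerna--Lions flow for relativistic particles in an electromagnetic field. \emph{Arch. Ration. Mech. Anal.}, 217:1029--1067, 2015.

\bibitem{LLT}
K.~L. Liss, K.~Luan, and C.~Tan. Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport. arXiv:2611.24784, 2026.

\bibitem{Rowan}
K.~Rowan. On anomalous diffusion in the Kraichnan model and correlated-in-time variants. \emph{Arch. Ration. Mech. Anal.}, 248:93, 2024.

\bibitem{Sh}
A.~V. Shaposhnikov. Some remarks on Davie's uniqueness theorem. \emph{Proc. Edinb. Math. Soc.}, 59:1019--1035, 2016.

\end{thebibliography}
\end{document}
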